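\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sink}{\textsc{Sink}}
\newcommand{\Search}{\textsc{Search}}

\title{Solving Acyclic Unique Sink Orientations in Deterministic Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Random Facet finds the sink of an acyclic unique sink orientation (AUSO) of the $n$-cube in subexponential expected time. Without randomness, the best bound has been the $O(1.61^n)$ of Szab\'o and Welzl from 2001, and it has been open whether $2^{o(n)}$ is possible. We show that it is. Our deterministic algorithm needs $2^{O(n(\log\log n)^2/\log n)}$ vertex evaluations and time. It builds on two ideas from G\"artner and Thomas's study of niceness: progress is measured by what a vertex can still reach, and joins take the place of random choices. We extend joins from vertices to faces, which reduces the problem to a game on ample sets. We then win this game by an entropy argument on several scales.
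\end{abstract}

\section{Introduction}
Randomization is behind the best combinatorial bounds for the simplex method. The Random Facet rule of Kalai~\cite{kalai} and of Matou\v{s}ek, Sharir and Welzl~\cite{msw} takes a subexponential expected number of steps, and its analysis uses very little of the geometry of linear programs. It is natural to ask whether the same few properties also give a subexponential \emph{deterministic} algorithm. In G\"artner's abstract optimization problems they do not: there, every deterministic algorithm is exponential~\cite{aop}.

The standard setting for this question is that of \emph{unique sink orientations} (USO)~\cite{sw78,SW}. These are the orientations of the $n$-cube in which every nonempty face has exactly one sink. An oracle reveals the edge directions at any vertex, and the task is to find the sink of the whole cube. Acyclic USO (AUSO) arise from linear programs over combinatorial cubes, and from turn-based stochastic games in which one player has two actions per state~\cite{ludwig,hz}. Such games have recently been solved in deterministic time quasipolynomial in the bit length of the input~\cite{openai}. An algorithm for AUSO has no access to the numbers in the input.

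On AUSO, Random Facet needs at most $e^{2\sqrt n}$ vertex evaluations in expectation~\cite{G02}. Very recently, Hansen and Zwick lowered this to $e^{\sqrt{(2+o(1))n}}$~\cite{hz}. The deterministic side has not kept up. The Fibonacci Seesaw of Szab\'o and Welzl~\cite{SW} needs $O(1.61^n)$ evaluations on any USO, and we know of no algorithm that has improved its base by exploiting acyclicity. Schurr and Szab\'o proved a lower bound of $\Omega(n^2/\log n)$~\cite{ss04}.

In this paper we prove that the deterministic complexity is not exponential.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that finds the sink of every $n$-dimensional AUSO with $2^{O(n(\log\log n)^2/\log n)}$ vertex evaluations. Its running time obeys the same bound.
\end{theorem}

Our starting point is the work of G\"artner and Thomas~\cite{gt} on Welzl's \emph{reachmaps} and \emph{niceness}. The reachmap of a vertex lists the coordinates that can still change on directed paths from it. They derandomize Random Edge on nice orientations by computing \emph{joins}, that is, vertices reachable from several given ones. We use a finer measure of progress: for a block of coordinates, we ask which \emph{patterns} can still be reached.

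In Section~\ref{sec:join} we generalize joins so that they produce whole reachable faces. This allows us to keep the known reachable patterns \emph{ample} in the sense of~\cite{lawrence,bcdk}. In Section~\ref{sec:game} we study a game in which one player deletes faces and the other has to retreat to ample subsets. We show that very few deletions force the empty set. In Section~\ref{sec:alg} we turn this strategy into an algorithm, in which deleting a face means solving it recursively. As a by-product, $n$ can be replaced by the size of the reachmap of the starting vertex.

Some ingredients have close relatives. Ample sets were connected to USO and to partial shellings by Chalopin, Chepoi, Moran and Warmuth~\cite{ccmw}, and to payoff games by Chepoi and Maat~\cite{cm}. Our recursion makes a cheaper call to collect witnesses before it chooses a face. This goes back to Kalai's active facets~\cite{kalai} and is central in~\cite{hz}, where the choice is random. It also resembles the precision parameters of Parys~\cite{parys}. The decomposition in Lemma~\ref{lem:dichotomy} is in the spirit of correlation rounding~\cite{rt} and of decompositions into nearly product measures~\cite{austin}.

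\section{Preliminaries}\label{sec:prelim}
Logarithms are binary. For a finite set $A$ of coordinates, $Q^A=2^A$ is the vertex set of the cube over $A$, and $Q^n=Q^{[n]}$. The symbol $\oplus$ denotes symmetric difference. The \emph{face} through $v$ with \emph{directions} $J$ is $F_{J,v}=\{u : u\oplus v\subseteq J\}$. Its dimension is $|J|$ and its codimension is $|A|-|J|$.

Fix an AUSO of $Q^n$. The \emph{outmap} $s(v)$ is the set of coordinates of the edges that leave $v$. A \emph{vertex evaluation} returns $s(v)$. We need the following standard facts.

\begin{lemma}[\cite{SW}, see also~\cite{gt}]\label{lem:basic}
In every USO:
\begin{enumerate}[(i)]
\item $(u\oplus v)\cap(s(u)\oplus s(v))\neq\emptyset$ for all $u\neq v$.
\item Every face has a unique source. Inside the face, there are directed paths from the source to every vertex, and from every vertex to the sink.
\end{enumerate}
\end{lemma}

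\subparagraph*{Reach sets.}
For a face $F$ and $v\in F$, let $R_F(v)$ be the set of vertices reachable from $v$ by directed paths inside $F$, including $v$ itself. For $W\subseteq F$, put $R_F(W)=\bigcup_{v\in W}R_F(v)$. The \emph{reachmap} $r(v)$ is the union of the outmaps of the vertices in $R_{Q^n}(v)$. The next lemma is our only use of acyclicity.

\begin{lemma}\label{lem:noreturn}
Let $F'\subseteq F$ be faces, let $t$ be the sink of $F'$, and let $x\in F$ be an out-neighbor of $t$. Then $R_F(x)\cap F'=\emptyset$.
\end{lemma}
\begin{proof}
Every vertex of $F'$ reaches $t$. A path from $x$ into $F'$ would thus close a directed cycle.
\end{proof}

\subparagraph*{Ample sets.}
The \emph{trace} of $S\subseteq Q^A$ on $B\subseteq A$ is $S|_B=\{v\cap B: v\in S\}$. We say that $S$ \emph{shatters} $J$ if $S|_J=Q^J$. The set $S$ is \emph{ample} if, for every $J$ that it shatters, it contains a face with directions $J$. The empty set shatters nothing and is ample. It is immediate from the definition that traces of ample sets are ample.

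We use the Sauer--Shelah lemma~\cite{sauer,shelah} in the following form. Let $1\le D\le b$. A subset of a cube of dimension at most $b$ that shatters no set of size $D$ has at most $\sum_{t<D}\binom bt\le(eb/D)^D$ elements.

\section{Joining faces}\label{sec:join}
The join of~\cite{gt} moves two vertices towards each other along directed edges, guided by Lemma~\ref{lem:basic}(i). In this section we do the same with two parallel faces.

\begin{lemma}\label{lem:join}
Let $F$ be a face and suppose that $W\subseteq F$ shatters $J$. With at most $2^{|J|}(1+n|J|)$ vertex evaluations we can find $z\in R_F(W)$ with $J\subseteq s(z)$. In particular, $F_{J,z}\subseteq R_F(W)$.
\end{lemma}
\begin{proof}
We use induction on $|J|$. For $J=\emptyset$, any $z\in W$ will do. Otherwise, pick $j\in J$ and let $I=J\setminus\{j\}$. Coordinate $j$ splits $F$ into facets $F_0$ and $F_1$, and both $W\cap F_0$ and $W\cap F_1$ shatter $I$. By induction we find
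\[
z_0\in F_0\cap R_F(W),\qquad z_1\in F_1\cap R_F(W),\qquad I\subseteq s(z_0)\cap s(z_1).
\]
We maintain these three properties.

If $j$ is in one of the two outmaps, we are done. If not, Lemma~\ref{lem:basic}(i) gives a coordinate $i\in z_0\oplus z_1$ that lies in exactly one of them, say in $s(z_0)$. Note that $i\notin J$. Then $z_0$ is the source of $F_{I\cup\{i\},z_0}\subseteq F_0$ and reaches all of this face. We evaluate the $2^{|I|}$ vertices of $F_{I,z_0\oplus\{i\}}$ and replace $z_0$ by their source. This decreases $|(z_0\oplus z_1)\setminus I|$ by one, so it happens at most $n$ times.

The number $E(l)$ of evaluations for $|J|=l$ satisfies $E(0)=1$ and $E(l)\le2E(l-1)+n2^{l-1}$, which gives the bound. The last statement holds because $z$ is the source of $F_{J,z}$.
\end{proof}

\begin{corollary}\label{cor:complete}
Let $A$ be a set of $a$ directions of a face $F$, and let $W\subseteq F$ consist of vertices with distinct traces on $A$. In time $2^{O(a)}n^{O(1)}$ we can extend $W$ to a set $W'\subseteq R_F(W)$, again with distinct traces, such that $W'|_A$ is ample.
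\end{corollary}
\begin{proof}
Suppose that the current trace shatters some $J\subseteq A$ but contains no face with directions $J$. Apply Lemma~\ref{lem:join} and add those vertices of $F_{J,z}$ whose traces are new. There is at least one such vertex, so we repeat this at most $2^a$ times.
\end{proof}

We call $W'$ the \emph{completion} of $W$ on $A$.

\section{The clearing game}\label{sec:game}
This section is purely combinatorial. The \emph{clearing game} is played by Remover and Keeper, and a position is an ample set $S\subseteq Q^A$. In each round, Remover names a set $\K$ of faces of $Q^A$. Keeper then replaces $S$ by an ample subset of $S$ that is disjoint from all faces in $\K$. Remover wants to reach $S=\emptyset$.

Our parameters depend on a sufficiently large integer $k$:
\[
h=\lceil3\log k\rceil+8,\qquad \gamma=\frac{2h}{k},\qquad a_i=k^3(2k^2)^i\ \ (0\le i\le k),\qquad \sigma=(8k^5)^k.
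\]
The \emph{price} of a face of codimension $l$ is $2^{-\gamma l}$, and the price of a round is the sum of the prices of its faces. If an $n$-cube can be solved at cost $2^{\gamma n}$, the price of a face is the relative cost of solving it.

\begin{theorem}\label{thm:game}
Let $|A|=a_k$. From every position, Remover can force $S=\emptyset$ in at most $\sigma$ rounds, each of price at most $3a_k2^{-8k^2}$. Each of her moves can be computed from the preceding play in time $2^{O(a_k)}$.
\end{theorem}

The idea is to destroy all faces of $S$ of a given dimension. If many of them pass through one vertex, Remover deletes that vertex. If not, then on some smaller block $B$ they have many parallel traces. An ample set with many parallel faces contains a face of larger dimension. So it is enough to destroy somewhat \emph{larger} faces on $B$, relative to its size, and this is done recursively.

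\subsection{A dichotomy for families of faces}
We write a face $\rho$ of $Q^A$ as a word in $\{0,1,*\}^A$, with stars in its directions. The trace $\rho|_B$ is then the restriction of this word to $B$.

Let $b\ge k^3$ be a multiple of $k$, let $|A|=a=2k^2b$, and let $0\le d\le a$. For $B\subseteq A$ of size $b$, call a set of faces of $Q^B$ \emph{thin} if, for every $J\subseteq B$ with $|J|\ge(d/a-1/k)b$, it has at most $2^{(h-8)b/k}$ faces with directions $J$.

\begin{lemma}\label{lem:dichotomy}
Let $\T$ be a nonempty family of $d$-dimensional faces of $Q^A$. Suppose that every vertex lies in fewer than $2^{-ha/k}|\T|$ of them. Then there is a set $B\subseteq A$ of size $b$ such that, for every thin set $\mathcal G$ of faces of $Q^B$, at most $2^{-b/k^3}|\T|$ members of $\T$ have their trace in $\mathcal G$.
\end{lemma}
\begin{proof}
A \emph{model} $q$ assigns to each $i\in A$ a probability distribution on the two outcomes ``star'' and ``no star'', with both probabilities at least $1/(3k)$. Let $q_i(\rho)$ be the probability of the outcome that $\rho$ has at $i$, and put
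\[
L_q(\rho)=\frac1a\sum_{i\in A}\log\frac1{q_i(\rho)},\qquad q_B(\rho)=\prod_{i\in B}q_i(\rho).
\]

First, we split most of $\T$ into pieces. Let $\mathcal U$ be the family of members not yet used, and proceed while $|\mathcal U|\ge2^{-b}|\T|$. Take the least $j\in\{0,\dots,k\}$ for which there is a model $q$ such that at least $4^{-b(k-j)}|\mathcal U|$ members of $\mathcal U$ satisfy $L_q(\rho)\le j/k$. The uniform model shows that $j$ exists, and $j\ge1$ because $L_q>0$. These members form the next \emph{piece} $\Pc$, with model $q$ and level $j$. Note that $|\Pc|\ge2^{-(2k+1)b}|\T|$.

\begin{claim}\label{cl:predict}
Let $\Pc$ be a piece of level $j$. For each $i\in A$, let $\pi_i$ be a distribution on $\{0,1,*\}$ with all probabilities at least $1/(3k)$. Then all but at most $2\cdot4^{-b}|\Pc|$ members $\rho$ of $\Pc$ satisfy
\begin{equation}\label{eq:predict}
\frac1a\sum_{i\in A}\log\frac1{\pi_i(\rho_i)}>\frac{j+h-3}{k}.
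\end{equation}
\end{claim}
The probabilities $\pi_i(*)$ define a model $q'$. Conditioning each $\pi_i$ on $\{0,1\}$ defines a product distribution $p$ on $Q^A$. If $p(\rho)$ denotes the measure of the face $\rho$, then
\[
\prod_{i\in A}\pi_i(\rho_i)=2^{-aL_{q'}(\rho)}\,p(\rho).
\]
By the minimality of $j$, fewer than $4^{-b(k-j+1)}|\mathcal U|\le4^{-b}|\Pc|$ members have $L_{q'}(\rho)\le(j-1)/k$. Moreover, at most $4^{-b}|\Pc|$ members have $p(\rho)\ge2^{-(h-2)a/k}$. Otherwise, a vertex drawn from $p$ would lie, on average, in more than
\[
4^{-b}|\Pc|\,2^{-(h-2)a/k}\ \ge\ 2^{-(2k+3)b-(h-2)a/k}|\T|\ \ge\ 2^{-ha/k}|\T|
\]
members, where we used $(2k+3)b\le2a/k$. This contradicts the hypothesis. All remaining members satisfy~\eqref{eq:predict}, which proves the claim.

\medskip
Call a member $\rho$ of a piece $\Pc$ with model $q$ \emph{typical} for $B$ if
\begin{enumerate}[(a)]
\item $\rho$ has at least $(d/a-1/k)b$ stars in $B$, and
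\item at most $q_B(\rho)\,2^{-(h-7)b/k}|\Pc|$ members of $\Pc$ have the trace $\rho|_B$.
\end{enumerate}
Put $\Lambda=\log(3k)$ and $\xi=\exp(-b/(8k^2\Lambda^2))$.

\begin{claim}\label{cl:typical}
For uniform and independent $\rho\in\Pc$ and $B\subseteq A$ of size $b$, the face $\rho$ is typical for $B$ with probability at least $1-4\xi$.
\end{claim}
By Hoeffding's inequality for sampling without replacement~\cite{hoeffding}, (a) fails with probability at most $\exp(-2b/k^2)\le\xi$.

For (b), reveal the elements $i_1,\dots,i_b$ of $B$ in random order. Let $P^t_i$ be the distribution of the letter at $i$ in a uniform member of $\Pc$, conditioned on agreeing with $\rho$ at $i_1,\dots,i_{t-1}$. Smooth it to
\[
\pi^t_i=(1-1/k)P^t_i+1/(3k).
\]
For a fixed sequence $i_1,\dots,i_b$, fewer than $3^b$ systems $(\pi^t_i)_{i\in A}$ occur as $\rho$ and $t$ vary. Apply Claim~\ref{cl:predict} to each of them. With probability at least $1-2(3/4)^b\ge1-2\xi$, the face $\rho$ satisfies~\eqref{eq:predict} for all of $\pi^1,\dots,\pi^b$. Call this event $\mathcal E$.

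Define
\[
Y^t_i=\log\frac{q_i(\rho)}{\pi^t_i(\rho_i)}\in[-\Lambda,\Lambda],\qquad X_t=Y^t_{i_t}.
\]
On $\mathcal E$, the average of $Y^t_i$ over $i\in A$ exceeds $(h-3)/k$, because $L_q(\rho)\le j/k$. Leaving out $i_1,\dots,i_{t-1}$ changes this average by at most $2\Lambda b/a\le1/k$. Hence, on $\mathcal E$,
\[
\mu_t:=\mathbb E[X_t\mid\rho,i_1,\dots,i_{t-1}]\ge(h-4)/k\qquad\text{for all }t.
\]
The variables $X_t-\mu_t$ are martingale differences of absolute value at most $2\Lambda$. By the Azuma--Hoeffding inequality~\cite{hoeffding}, their sum is below $-b/k$ with probability at most $\xi$. So $\sum_tX_t\ge(h-5)b/k$ with probability at least $1-3\xi$. In that case, the fraction of $\Pc$ with trace $\rho|_B$ is
\[
\prod_{t=1}^bP^t_{i_t}(\rho_{i_t})\ \le\ (1-1/k)^{-b}\,q_B(\rho)\,2^{-\sum_tX_t}\ \le\ q_B(\rho)\,2^{-(h-7)b/k}.
\]
This proves the claim.

\medskip
By averaging over all pieces, there is a single $B$ for which at most $4\xi|\T|$ members of pieces are not typical. Let $\mathcal G$ be thin and consider one piece $\Pc$. The number $q_B(\rho)$ depends only on the directions $J$ of $\rho|_B$, and these numbers sum to $1$ over all $J\subseteq B$. By (a), (b) and thinness, the number of typical members of $\Pc$ with trace in $\mathcal G$ is at most
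\[
2^{(h-8)b/k}\,2^{-(h-7)b/k}\,|\Pc|=2^{-b/k}|\Pc|.
\]
Adding the atypical members and those in no piece, the fraction of $\T$ with trace in $\mathcal G$ is at most $2^{-b/k}+4\xi+2^{-b}\le6\xi$. Since $b\ge k^3$ and $k$ is large, $6\xi\le2^{-b/k^3}$.
\end{proof}

A suitable $B$ can be found in time $2^{O(a)}$. Indeed, for a given $B$, the worst thin set consists of the most frequent traces for each $J$, and we can try all $B$.

\subsection{Remover's strategy}
\begin{proof}[Proof of Theorem~\ref{thm:game}]
Let $d_i=(1-i/k)a_i$. We prove the following statement by induction on $i$.
\begin{quote}
On $a_i$ coordinates, Remover can force within $(8k^5)^i$ rounds that $S$ shatters no set of size $d_i$. Each round has price at most $3a_k2^{-8k^2}$.
\end{quote}
Since $d_k=0$ and every nonempty set shatters $\emptyset$, the case $i=k$ gives the theorem. For $i=0$, Remover names one vertex, at price $2^{-2hk^2}$.

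Now let $i\ge1$, and put $a=a_i$, $b=a_{i-1}$ and $d=d_i$. As $S$ stays ample, it suffices to destroy all $d$-dimensional faces of $S$. Remover plays in phases of two steps.

\emph{Step 1.} Let $\T$ be the family of $d$-dimensional faces contained in $S$. While $\T\neq\emptyset$ and some vertex lies in at least $2^{-ha/k}|\T|$ members, she selects this vertex and deletes those members from $\T$. Initially $|\T|\le3^a$, so she selects at most $1+(a\ln3)2^{ha/k}\le3a2^{ha/k}$ vertices. She names them all in one round, at price at most
\[
3a\,2^{ha/k}\,2^{-\gamma a}=3a\,2^{-ha/k}\le3a_k2^{-8k^2}.
\]
After Keeper's reply, all $d$-dimensional faces of $S$ are in the reduced family $\T$. If it is empty, she is done.

\emph{Step 2.} Otherwise, Lemma~\ref{lem:dichotomy} applies to $\T$ and yields a set $B$. Remover plays the strategy for $i-1$ on $S|_B$. Whenever it names a face $G$ of $Q^B$, she names the face $\{v\in Q^A:v\cap B\in G\}$, which has the same codimension and price. Keeper's replies have ample traces on $B$, so they are legal replies in the smaller game. In the end, $S|_B$ shatters no set of size $d_{i-1}$.

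We claim that the faces contained in $S|_B$ now form a thin set. Let $J\subseteq B$ with $|J|\ge(d/a-1/k)b=d_{i-1}-2b/k$. View the faces of $S|_B$ with directions $J$ as a subset of $Q^{B\setminus J}$. If this subset shattered a set $I$ of size $2b/k$, then $S|_B$ would shatter $I\cup J$, which has size at least $d_{i-1}$. By the Sauer--Shelah lemma, the number of these faces is therefore at most
\[
(ek/2)^{2b/k}\le k^{3b/k}\le2^{(h-8)b/k},
\]
as claimed.

Every $d$-dimensional face that is still contained in $S$ belongs to $\T$ and has its trace in this thin set. Thus, a phase multiplies the number of such faces by at most $2^{-b/k^3}$. After $2ak^3/b=4k^5$ phases, at most $3^a4^{-a}<1$ are left. The number of rounds is at most $4k^5(1+(8k^5)^{i-1})\le(8k^5)^i$.

Finally, the choices in each phase take time $2^{O(a_k)}$. Remover can compute her next move by replaying the at most $\sigma\le2^{a_k}$ preceding rounds.
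\end{proof}

\section{From the game to an algorithm}\label{sec:alg}
In this section we let the AUSO play the part of Keeper. The obstacle is that we do not know which patterns are still reachable. We learn them from a recursive call, which optimistically assumes that we already know them all and stops at the first counterexample. This call has to be restarted many times. To pay for the restarts, we play many games at once on disjoint blocks.

From now on, let
\[
a=a_k,\qquad m=(\sigma a)^2,\qquad M=4m^26^a.
\]
For large $k$ we have $ma=k^9(512k^{16})^k\le k^{17k}$. It follows that
\begin{equation}\label{eq:params}
3a\,2^{-8k^2}\le\frac1{4m},\qquad 4(4M)^\sigma\le2^m,\qquad 2^{\gamma a}\ge2.
\end{equation}
For the second inequality, note that $\sigma\log(4M)=O(\sigma(a+\log\sigma))$.

\subsection{The algorithm}
There are two mutually recursive procedures. The procedure $\Sink(F)$ returns the sink of the face $F$. If $\dim F<ma$, it evaluates all vertices of $F$. Otherwise, it chooses disjoint sets $A_1,\dots,A_m$ of $a$ directions of $F$, and any vertex $v\in F$. It returns $\Search(F,v,(H_j)_{j\in[m]})$, where $H_j$ is the play that consists only of the starting position $Q^{A_j}$.

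In general, $\Search$ receives a face $F$, a vertex $v\in F$, and a play $H_j$ of the clearing game on $A_j$ for each $j$ in some set $I\subseteq[m]$. For $j\in I$, all coordinates in $A_j$ are directions of $F$. The plays have the same number of rounds, and Remover follows Theorem~\ref{thm:game} in each. We write $S_j$ for the last position of $H_j$, and $\K_j$ for Remover's next move. If $S'$ is a legal reply to $\K_j$, then $H_j+S'$ is the play extended by this round.

\medskip
\noindent\textbf{Procedure} $\Search(F,v,(H_j)_{j\in I})$
\begin{enumerate}
\item If $I=\emptyset$, return $\Sink(F)$. If some $S_j$ is empty, return $v$.
\item Set $x\leftarrow v$, and $W_i\leftarrow\emptyset$ for all $i\in I$.
\item Set $y\leftarrow\Search(F,x,(H_i+W_i|_{A_i})_{i\in I})$. If $y$ is the sink of $F$, return $y$.
\item Pick $j\in I$ with $y\cap A_j\notin W_j|_{A_j}$. Replace $W_j$ by the completion of $W_j\cup\{y\}$ on $A_j$.
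\item If some $z\in W_j$ has $z\cap A_j\notin S_j$, return $z$.
\item If there are $z\in W_j$ and $G\in\K_j$ with $z\cap A_j\in G$, do the following.
\begin{enumerate}[(a)]
\item Set $F'\leftarrow\{u\in F:u\cap A_j\in G\}$ and $t\leftarrow\Search(F',z,(H_i)_{i\in I\setminus\{j\}})$.
\item If $t$ is not the sink of $F'$, or if $t$ is the sink of $F$, return $t$.
\item Set $x$ to an out-neighbor of $t$ in $F$, and $W_i\leftarrow\emptyset$ for all $i\in I$.
\end{enumerate}
\item Go to line 3.
\end{enumerate}

Let $\tau$ be $\sigma$ minus the number of rounds played. If $I\neq\emptyset$ and $\tau=0$, all $S_j$ are empty and the call ends in line 1.

\begin{lemma}\label{lem:correct}
$\Sink(F)$ returns the sink of $F$. $\Search$ returns a vertex $u\in R_F(v)$ that is the sink of $F$ or has $u\cap A_j\notin S_j$ for some $j\in I$. One call of $\Search$ executes line 3 at most $M$ times, and line 6(a) at most once for each pair $(j,G)$.
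\end{lemma}
\begin{proof}
We use induction on $\dim F$ and, for fixed $\dim F$, on $\tau$. Every face in $\K_j$ has price less than $1$, and hence positive codimension. So line 3 decreases $\tau$, line 6(a) decreases the dimension, and the call of $\Sink$ in line 1 is on a smaller face than the enclosing call of $\Sink$.

Line 1 is correct by Lemma~\ref{lem:basic}(ii). Whenever we reach line 3, the following invariant holds: $x\in R_F(v)$, and for every $i\in I$ we have $W_i\subseteq R_F(x)$ and $W_i|_{A_i}$ is a legal reply to $\K_i$. This is clear after lines 2 and 6(c), because the empty set is always legal. Otherwise it follows from Corollary~\ref{cor:complete} and the failed tests in lines 5 and 6.

The call in line 3 is therefore valid. If it does not return the sink of $F$, then by induction the index $j$ in line 4 exists. Lines 3 and 5 return correct answers. In line 6(b), if $t$ is not the sink of $F'$, then by induction $t\cap A_i\notin S_i$ for some $i\in I\setminus\{j\}$. All returned vertices lie in $R_F(x)\subseteq R_F(v)$.

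In line 6(c), the new $x$ is reachable from the old one through $z$ and $t$. By Lemma~\ref{lem:noreturn}, it reaches no vertex of $F'$. All later members of the sets $W_i$ are reachable from it, so the pair $(j,G)$ never occurs again. There are at most $m3^a$ pairs. Between two executions of line 6(c), each execution of line 4 increases $\sum_i|W_i|$, and this sum is at most $m2^a$. Hence, line 3 is executed at most $(m3^a+1)(m2^a+1)\le M$ times.

In the call made by $\Sink(F)$ we have $S_j=Q^{A_j}$ for all $j$, so that call must return the sink.
\end{proof}

\subsection{The number of calls}
\begin{lemma}\label{lem:count}
On a face of dimension $n$, the procedure $\Sink$ generates at most $2^{\gamma n}$ calls of $\Sink$ and $\Search$, itself included.
\end{lemma}
\begin{proof}
We use induction on $n$. For $n<ma$ there is one call, so let $n\ge ma$. Consider a call of $\Search$ below the given call of $\Sink$, with no other call of $\Sink$ in between. Let its face have dimension $n'$. We show by induction on $|I|+\tau$ that it generates at most
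\[
U=2^{1-|I|}\,(4M)^\tau\,2^{\gamma n'}
\]
calls. Since $n'\ge a|I|$, the last inequality in~\eqref{eq:params} gives $U\ge2(4M)^\tau$.

If $I=\emptyset$, then $n'<n$, and there are at most $1+2^{\gamma n'}\le U$ calls. If $I\neq\emptyset$ and $\tau=0$, there is one call. Otherwise, each execution of line 3 generates at most $U/(4M)$ calls. Line 6(a), for a face $G$ of codimension $l$, generates at most $2U\cdot2^{-\gamma l}$ calls, which is $2U$ times the price of $G$. By Theorem~\ref{thm:game} and~\eqref{eq:params}, each $\K_j$ has price at most $1/(4m)$. By Lemma~\ref{lem:correct}, the total is at most
\[
1+M\cdot\frac U{4M}+m\cdot\frac{2U}{4m}\le U.
\]

The first call of $\Search$ has $|I|=m$, $\tau=\sigma$ and $n'=n$. Using~\eqref{eq:params} once more, $\Sink$ generates at most
\[
1+2^{1-m}(4M)^\sigma\,2^{\gamma n}\le1+\tfrac12\,2^{\gamma n}\le2^{\gamma n}
\]
calls.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
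Apart from its recursive calls, each call takes time $2^{O(ma)}n^{O(1)}$. This covers the exhaustive search in $\Sink$, the at most $M$ completions, and Remover's moves. By Lemmas~\ref{lem:correct} and~\ref{lem:count}, $\Sink(Q^n)$ finds the sink in time $2^{\gamma n+O(ma)}n^{O(1)}$.

For large $n$, choose $k=\lfloor\log n/(34\log\log n)\rfloor$. Then $ma\le k^{17k}\le\sqrt n$, and
\[
\gamma=O\!\left(\frac{\log k}k\right)=O\!\left(\frac{(\log\log n)^2}{\log n}\right).\qedhere
\]
\end{proof}

G\"artner and Thomas~\cite{gt} gave a version of the Fibonacci Seesaw whose cost is exponential only in the size of the reachmap. Their method of adding one coordinate at a time also works with our algorithm.

\begin{corollary}
Given a vertex $v$ of an AUSO, the sink can be found deterministically with $2^{o(|r(v)|)}$ vertex evaluations.
\end{corollary}
\begin{proof}
Start with $J=\emptyset$. Find the sink $t$ of $F_{J,v}$ by Theorem~\ref{thm:main}. If $s(t)\ne\emptyset$, add a coordinate of $s(t)$ to $J$ and repeat. Every such $t$ is reachable from $v$, so $J\subseteq r(v)$ throughout. We thus solve at most $|r(v)|+1$ faces, each of dimension at most $|r(v)|$.
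\end{proof}

\section{Conclusions}
We have shown that randomness is not needed to solve AUSO in time $2^{o(n)}$. The result is asymptotic, and our constants are far too large for practical use. The algorithm is also not a pivot rule, since it returns to vertices that it stored earlier.

A large gap to the randomized bound $2^{O(\sqrt n)}$ remains. Our loss comes from the clearing game, where each of the $k$ scales gains only a $1/k$ fraction of the dimension. Is there a deterministic algorithm with $2^{O(n^{1-\varepsilon})}$ evaluations, for some $\varepsilon>0$?

Finally, our proof does not cover cyclic USO, for which Lemma~\ref{lem:noreturn} fails. All other steps are valid for them. A substitute for this lemma would be of particular interest, because general linear programs reduce to USO that need not be acyclic~\cite{gs}.

\end{document}
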